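\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{prop}{Proposition}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Sch}{\mathbb S}
\newcommand{\g}{\mathfrak g}
\newcommand{\la}{\lambda}
\newcommand{\T}{\mathcal T}
\newcommand{\B}{\mathcal B}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\soc}{soc}

\begin{document}

\title[Howe duality without complete reducibility]{Howe Duality for Lie
Superalgebras without Complete Reducibility}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Howe duality for the four families of complex dual pairs of Lie
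superalgebras (general linear, queer, orthosymplectic and periplectic) acting
on a symmetric algebra, with no restriction on the ranks. The action is in
general not completely reducible. We show that the irreducible submodules occur
with multiplicity one and form the graph of a bijection, and that the same holds
for the irreducible quotients. We also find the composition factors of every
multiplicity space. For real dual pairs the corresponding statement is false.

\vspace{.3cm}
\noindent{\bf Key words:} Lie superalgebra, Howe duality, tensor module,
translation functor.

\vspace{.3cm}
\noindent{\bf Mathematics Subject Classifications (2020)}: 17B10, 22E46.
\end{abstract}

\maketitle

\section{Introduction}

Howe duality pairs off the irreducible representations of two mutually
centralizing groups or algebras acting on a Fock space. It comes in two forms.
If one member is a reductive group that preserves degrees, the Fock space is a
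multiplicity-free direct sum \cite{H1}. For noncompact real pairs there is no
such sum, and Howe's theorem \cite{H2} is that the irreducible quotients still
form the graph of a bijection.

The model result for Lie superalgebras is of the first kind. Cheng and Wang
\cite[Theorem 3.2]{CW1} established the decomposition
\begin{equation}\label{cw}
S(\C^{m|n}\otimes\C^{p|q})\cong\bigoplus_\la V^\la_{m|n}\otimes V^\la_{p|q},
\end{equation}
summed over the partitions with $\la_{m+1}\le n$ and $\la_{p+1}\le q$, and wrote
down the highest weight vectors; see also \cite{BPT,S2}. It is essential here
that the natural module $V=\C^{m|n}$ occurs without its dual. Complete
reducibility is lost in general once copies of $V^*$ are added, or once $GL(m|n)$
is replaced by an orthosymplectic or periplectic supergroup.

In this paper we prove Howe duality in all these situations. Let $G$ be
$GL(m|n)$, $Q(n)$, $OSp(m|2n)$ or $P(n)$. Let $\omega$ be the symmetric algebra
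of any finite sum of copies of $V$, $V^*$ and their parity shifts, and let $\g'$
be the dual Lie superalgebra of quadratic operators. For an irreducible
$G$-module $L$ we show that the $\g'$-module $\Hom_G(L,\omega)$ has finite
length, is multiplicity-free, and has at most one irreducible submodule. Different
$L$ share no composition factor. Hence the socle of $\omega$ is a
multiplicity-free sum of the form \eqref{cw} (Theorem~\ref{main}). Howe's
formulation by quotients follows (Corollary~\ref{quot}).

Let us compare this with earlier work. The duality was known in completely
reducible cases: for ordinary reductive $G$ \cite{H1,CZ}, for \eqref{cw} and its
queer analogue \cite{CW2,S2}, and for $G=OSp(1|2n)$ \cite{MS}. Merino and
Salmasian \cite{MS} classified the reductive dual pairs and proved a double
commutant theorem for all of them. Davidson, Kujawa and Muth \cite{DKM} proved a
double centralizer theorem in the periplectic case. Coulembier \cite{C} analyzed
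the pair $(osp(m|2n),sl_2)$, including its non-semisimple cases. L\'avi\v cka and
Merino \cite{LM} note that the duality by quotients had not been obtained for Lie
superalgebras, over either $\C$ or $\R$. We prove it over $\C$ for the Fock
spaces above. Over $\R$ it fails, already for $(gl(1,\R),gl(2|2,\R))$
(Proposition~\ref{real}).

The proof rests on a property of the indecomposable summands $T(\la)$ of tensor
powers, which are labeled by Young diagrams. Each has an irreducible socle, and
if $T(\la)$ and $T(\mu)$ have the same socle then both embed in
$T(\la\cup\mu)$. The first assertion is due to Brundan and Stroppel \cite{BS} for
$GL(m|n)$ and to Heidersdorf, Nehme and Stroppel \cite{HNS} for $OSp(m|2n)$. For
$P(n)$ it follows at once from \cite{BDE}; see also \cite{N}. The second
assertion is what Howe duality needs, because the diagrams occurring in $\omega$
are closed under union. We prove both by induction with translation functors.
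Inductions of this kind appear in Irving's work on parabolic category
$\mathcal O$ \cite{I} and, with Jacquet functors, in the $p$-adic theory
\cite{GS}.

The paper is arranged as follows. Section~\ref{prelim} recalls the completely
reducible theory and introduces the $T(\la)$. Section~\ref{duality} derives the
duality from the property just stated. That property is proved in
Section~\ref{three} for the first three families and in Section~\ref{peri} for
$P(n)$.

\section{The Completely Reducible Picture}\label{prelim}

We usually omit the prefix \emph{super}. A $G$-module is rational and
finite-dimensional, except for $\omega$ itself. Hom spaces contain both even and
odd maps, individual maps are homogeneous, and isomorphisms may be odd.

We put $\omega=S(E)$, with $E$ as in the table below. The Lie superalgebra
$\g'$ consists of the $G$-invariant symmetrized quadratic elements in the algebra
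of polynomial differential operators on $\omega$.
\[
\begin{array}{l|l|l|l}
G&E&\g'&H\\ \hline
GL(m|n)&V\otimes\C^{p|q}\oplus V^*\otimes\C^{r|s}&gl(p+r|q+s)
 &\alpha_{p+1}\le q,\ \beta_{r+1}\le s\\
Q(n)&V^{\oplus p}\oplus (V^*)^{\oplus r}&\mathfrak q(p+r)
 &\alpha_{p+1}=\beta_{r+1}=0\\
OSp(m|2n)&V\otimes\C^{p|q}&spo(2p|2q)&\la_{p+1}\le q\\
P(n)&V\otimes\C^{p|q}&\mathfrak p(p+q)&\la_{p+1}\le q
\end{array}
\]
The even subgroup of $OSp(m|2n)$ is $O(m)\times Sp(2n)$. These are the four
families of irreducible reductive dual pairs in $spo(E\oplus E^*)$ \cite{MS}.

A \emph{label} $\la$ is a pair $(\alpha,\beta)$ of partitions for $GL(m|n)$, a
pair of strict partitions for $Q(n)$, and a single partition in the other two
cases. We identify labels with their diagrams, shifted ones for $Q(n)$. This
gives meaning to $|\la|$, $\la\subseteq\mu$, $\la\cup\mu$, and $\la\pm b$ for an
addable or removable box $b$. The last column of the table defines a set $H$ of
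labels. It is closed under unions and under passing to smaller labels.

Let $U=V\oplus V^*$ in the first two cases and $U=V$ in the last two. On
$U^{\otimes k}$ we have an action of the semisimple algebra $A_k$, which is
$(\C\oplus\C)\wr S_k$ for $GL(m|n)$, $(Cl_1\oplus Cl_1)\wr S_k$ for $Q(n)$, and
$\C S_k$ otherwise. Here the Clifford algebra $Cl_1$ is generated by the odd
involution of $V$ or $V^*$. The irreducible $A_k$-modules are indexed by the
labels of size $k$, and induction to $A_{k+1}$ adds a box in all possible ways
\cite{K}. Choose primitive even idempotents $e_\la$, and set
\[
\Sch_\la=e_\la U^{\otimes k},\qquad D_\la=e_\la A_ke_\la .
\]
Thus $D_\la$ is $\C$ or $Cl_1$.

Let $\mathfrak k'\subset\g'$ be the subalgebra preserving degrees. By \eqref{cw}
and its queer analogue \cite{CW2},
\begin{equation}\label{dec}
\omega\cong\bigoplus_{\la\in H}\Sch_\la\otimes_{D_\la}F_\la .
\end{equation}
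The $F_\la$ are pairwise non-isomorphic irreducible $\mathfrak k'$-modules. Up to
a fixed character, their highest weights are those given in \cite{CW1,CW2}.

We use the first fundamental theorem of invariant theory \cite{S1,DLZ} in the
following form. Every $G$-map $U^{\otimes k}\to U^{\otimes l}$ is a linear
combination of composites of an element of $A_k$, some contractions, some
insertions of quadratic invariants, and an element of $A_l$, in this order. In
particular, modulo maps factoring through lower tensor powers,
$\End_G(U^{\otimes k})$ is a quotient of $A_k$.

It follows that $\Sch_\la$ has at most one indecomposable summand which is not a
summand of any $U^{\otimes k}$ with $k<|\la|$. We call it $T(\la)$, and we put
$T(\la)=0$ if there is none. The nonzero $T(\la)$ are pairwise non-isomorphic and
exhaust the indecomposable summands of the tensor powers of $U$. If
$T(\la)\neq0$, its endomorphism algebra modulo maps factoring through lower
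powers is $D_\la$.

Finite direct sums of the $T(\la)$ are called \emph{tensor modules}. Since the
even subgroup $G_{\bar0}$ is reductive, there are enough injective $G$-modules,
and they are also projective. Since $V$ is faithful, every module is a
subquotient of a tensor module. So all injective modules are tensor modules.

\begin{lem}\label{basic}
\begin{enumerate}
\item Every indecomposable summand of $\Sch_\kappa$ is a $T(\la)$ with
$\la\subseteq\kappa$.
\item Every indecomposable summand of $T(\la)\otimes U$ is a $T(\kappa)$ with
$\kappa\subseteq\la+b$ for some addable box $b$. Each nonzero $T(\la+b)$ occurs,
and for $G=P(n)$ it occurs once.
\item Suppose that $T(\la)$ has irreducible socle and does not embed in any
$U^{\otimes k}$ with $k<|\la|$. If $T(\la)$ embeds in $T(\kappa)$, then
$\la\subseteq\kappa$.
\end{enumerate}
\end{lem}

\begin{proof}
Suppose $\la\not\subseteq\kappa$. A composite as above without contractions has
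the form $v\mapsto a(v\otimes w)$ with $a\in A_l$. By the branching rule it
induces the zero map $\Sch_\la\to\Sch_\kappa$. So every map
$\Sch_\la\to\Sch_\kappa$ is a sum of maps factoring through powers
$U^{\otimes k}$ with $k<|\la|$.

As $\End_G(T(\la))$ is local, this proves (1). Under the hypothesis of (3), each
of these maps kills the socle of $T(\la)$, which proves (3).

For (2), note that $\Sch_\la\otimes U$ is a sum of copies of the $\Sch_{\la+b}$.
Each of them occurs, and occurs once for $P(n)$. By (1), the summands of
$\Sch_\la$ other than $T(\la)$ come from lower tensor powers, so they cannot
contribute $T(\la+b)$.
\end{proof}

By \eqref{dec}, the indecomposable $G$-summands of $\omega$ are exactly the
nonzero $T(\la)$ with $\la\in H$.

\section{Multiplicity-free Socles and Howe Duality}\label{duality}

The following theorem is proved in Sections~\ref{three} and~\ref{peri}.

\begin{thm}\label{tensor}
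Let $T(\la)$ and $T(\mu)$ be nonzero.
\begin{enumerate}
\item The socle of $T(\la)$ is irreducible, and each of its endomorphisms extends
to $T(\la)$.
\item If $\soc T(\la)\cong\soc T(\mu)$, then $T(\la)$ and $T(\mu)$ both embed in
$T(\la\cup\mu)$.
\end{enumerate}
\end{thm}

To pass to $\g'$ we need a density statement. Let $\omega_{\le k}$ be the space
of polynomials of degree at most $k$.

\begin{lem}\label{dense}
Every $G$-map $\omega_{\le k}\to\omega$ is given by an element of the enveloping
algebra of $\g'$.
\end{lem}

\begin{proof}
Restriction to $\omega_{\le k}$ is a $G$-equivariant bijection from the
differential operators of order at most $k$ onto $\Hom_\C(\omega_{\le k},\omega)$.
So a $G$-map comes from an invariant differential operator. The invariant
operators are generated by $\g'$. This is the double commutant theorem of
\cite{MS}, and it follows from the first fundamental theorem by induction on the
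total degree of the symbol.
\end{proof}

Thus, for a $G$-module $M$, the $\g'$-submodules of $\Hom_G(M,\omega)$ are the
graded subspaces stable under composition with $G$-endomorphisms of $\omega$.

For $\la\in H$ with $T(\la)\ne0$, let $L'(\la)$ be the quotient of
$\Hom_G(T(\la),\omega)$ by the span of the maps that are not split injections.
An endomorphism of $\omega$ takes a split injection to any other map, so
$L'(\la)$ is an irreducible $\g'$-module. By \eqref{dec}, its component of lowest
degree is $F_\la$. Hence the $L'(\la)$ are pairwise non-isomorphic highest weight
modules, for a suitable Borel subalgebra.

For an irreducible $G$-module $L$ put
\[
\Theta(L)=\Hom_G(L,\omega),\qquad H(L)=\{\la\in H:\ \soc T(\la)\cong L\}.
\]

\begin{thm}\label{main}
Let $(G,\g')$ be any pair in the table, and let $L$ be an irreducible $G$-module
with $\Theta(L)\ne0$.
\begin{enumerate}
\item The set $H(L)$ has a largest element $\rho(L)$ with respect to inclusion.
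\item $\Theta(L)$ has finite length. Its composition factors are the $L'(\la)$
with $\la\in H(L)$, each occurring once.
\item $\Theta(L)$ has a unique irreducible submodule, namely $L'(\rho(L))$.
\end{enumerate}
Consequently the map $L\mapsto L'(\rho(L))$ is injective, and the socle of
$\omega$ under the joint action of $G$ and $\g'$ is multiplicity-free:
\[
\soc\omega\cong\bigoplus_{L} L\otimes_{\End_G(L)}L'(\rho(L)).
\]
\end{thm}

\begin{proof}
By Theorem~\ref{tensor}(1) the set $H(L)$ is nonempty, and for $\la\in H(L)$ the
module $T(\la)$ embeds in the injective hull of $L$. Choose $\rho\in H(L)$ with
$\dim T(\rho)$ maximal. Let $\la\in H(L)$. Then $\la\cup\rho\in H$, and both
$T(\la)$ and $T(\rho)$ embed in $T(\la\cup\rho)$. So $\la\cup\rho\in H(L)$, and
maximality gives $\la\cup\rho=\rho$. This proves (1). It also shows that $H(L)$
is finite and that $T(\la)$ embeds in $T(\rho)$.

Fix a decomposition of $\omega$ into homogeneous indecomposable summands. Let
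$\Theta_d\subseteq\Theta(L)$ consist of the maps into the sum of the summands of
dimension at least $d$. A map between summands that is nonzero on the socle is
injective. Hence $\Theta_d$ is a $\g'$-submodule.

For $\la\in H(L)$ with $\dim T(\la)=d$, restriction to the socle gives a
$\g'$-map $\Hom_G(T(\la),\omega)\to\Theta_d/\Theta_{d+1}$. A map lies in its
kernel exactly when it is not a split injection. By Theorem~\ref{tensor}(1), its
image consists of the classes of all maps from $L$ into the sum of the summands
isomorphic to $T(\la)$. So $\Theta_d/\Theta_{d+1}$ is the direct sum of the
$L'(\la)$ with $\la\in H(L)$ and $\dim T(\la)=d$. This proves (2). The last
nonzero $\Theta_d$ is $L'(\rho)$.

Let $0\ne f\in\Theta(L)$. Compose $f$ with the projection onto a summand $T(\la)$
in which it has a nonzero component, and then with an embedding of $T(\la)$ into
a summand $T(\rho)$. The result is a nonzero element of $L'(\rho)$. By
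Lemma~\ref{dense} it lies in the submodule generated by $f$. This proves (3).

The sets $H(L)$ are disjoint, which gives the injectivity. Finally, an
irreducible submodule for the joint action is generated by an irreducible
$G$-submodule $L$. It therefore lies in $L\otimes_{\End_G(L)}\Theta(L)$, and (3)
identifies it.
\end{proof}

Howe's original formulation uses quotients. Write the largest quotient of
$\omega$ that is a sum of copies of $L$ as
$L\otimes_{\End_G(L)}\widetilde\Theta(L)$.

\begin{cor}\label{quot}
If $\widetilde\Theta(L)\ne0$, then it has finite length and a unique irreducible
quotient, and this quotient determines $L$. Thus the irreducible quotients of
$\omega$ occur with multiplicity one and form the graph of a bijection.
\end{cor}

\begin{proof}
The graded dual of $\omega$ is $S(E^*)$, on which $\g'$ again acts by the
invariant quadratic operators. The module $E^*$ also appears in the table, and
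$\widetilde\Theta(L)$ is the graded dual of $\Hom_G(L^*,S(E^*))$. The degree
operator lies in $\g'+\C$, so all submodules are graded by degree. Now apply
Theorem~\ref{main}.
\end{proof}

\begin{rem}
\begin{enumerate}
\item For $G=GL(m|n)$ and $r=s=0$, the $T(\la)$ with $\la\in H$ are irreducible.
Then $\omega$ equals its socle, and Theorem~\ref{main} reduces to \eqref{cw}.
\item In general $\Theta(L)$ is reducible. Take $G=GL(n|n)$, $p=r=1$ and
$q=s=0$, so that $\g'=gl(2)$. Then $\Theta(\C)=\C[z]$, where $z$ is the quadratic
invariant. The invariant Laplacian sends $z^k$ to $k(k-1)z^{k-1}$, so the socle
is $z\C[z]$. Both $1$ and $z$ are joint highest weight vectors with trivial
$G$-weight. Joint highest weight vectors alone therefore do not give a bijection.
\item The socles of the $T(\la)$ are computed by diagrams in \cite{BS} for
$GL(m|n)$ and in \cite{HNS} for $OSp(m|2n)$. These rules make $\rho(L)$ explicit.
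\end{enumerate}
\end{rem}

It is natural to ask whether Corollary~\ref{quot} extends, as in \cite{H2}, to
the real dual pairs listed in \cite{MS}. It does not. The pair
$(GL(1,\R),gl(2|2,\R))$ acts on the Schr\"odinger model
$\mathcal S(\R^2)\otimes\Lambda(\xi_1,\xi_2)$. The group acts by dilations, with
normalizing factor $|t|^{(2-2)/2}=1$.

\begin{prop}\label{real}
This module has two non-isomorphic one-dimensional quotients on which $GL(1,\R)$
acts trivially.
\end{prop}

\begin{proof}
Consider evaluation at the origin, and the Berezin integral
$f\mapsto\int_{\R^2}\partial_{\xi_2}\partial_{\xi_1}f\,dx$. Both are invariant
under dilations, the second because $t^2|t|^{-2}=1$. In the four coordinates
$z_i$, the algebra $gl(2|2,\R)$ acts by the operators
\[
z_i\partial_j+\tfrac12(-1)^{|z_i|}\delta_{ij}
=(-1)^{|z_i||z_j|}\partial_jz_i-\tfrac12(-1)^{|z_i|}\delta_{ij}.
\]
So the two functionals afford the characters $\frac12\operatorname{str}$ and
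$-\frac12\operatorname{str}$.
\end{proof}

Both functionals are nonzero on the polynomial multiples of the Gaussian, so the
version for Harish-Chandra modules fails as well.

\section{Tensor Modules for $GL(m|n)$, $Q(n)$ and $OSp(m|2n)$}\label{three}

This section proves Theorem~\ref{tensor} for the first three families. The
induction is common to all of them and comes first. Its hypotheses are checked
case by case afterwards.

\subsection{Blocks and the Inductive Step}\label{induct}

Below we attach to each box a \emph{residue} $i$, which records its diagonal and,
for pairs, the diagram containing it. We also define an involution $i\mapsto i^*$
of the residues with at most one fixed point. Let $h_i(\la)$ be the number of
boxes of residue $i$ in $\la$. Then
$h_i(\la\cup\mu)=\max(h_i(\la),h_i(\mu))$. A removable box of $\nu$ of residue
$i$ is called \emph{good} if no box of residue $i^*$ can be added to $\nu$.

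We shall partition the labels into \emph{blocks} with four properties.
\begin{enumerate}
\item[(B1)] $\Hom_G(T(\la),T(\mu))=0$ if $\la$ and $\mu$ lie in different blocks.
\item[(B2)] Each block is closed under unions. The numbers $h_i-h_{i^*}$ and the
parity of $|\la|$ are constant on it. If $\la\subseteq\nu$ lie in one block and
$b\in\la$ is removable from $\nu$, then $\la-b$ and $\nu-b$ lie in one block.
\item[(B3)] If $\nu$ has no good box, then it is contained in every label of its
block.
\end{enumerate}
Since injective modules are tensor modules, (B1) splits the whole category of
$G$-modules into a direct sum indexed by the blocks. Let $b$ be a good box of
$\nu$, and let $\B$ and $\B^-$ be the blocks of $\nu$ and $\nu-b$. Tensoring with
$U$ and projecting gives exact biadjoint functors $\theta:\B^-\to\B$ and
$\theta^*:\B\to\B^-$.
\begin{enumerate}
\item[(B4)] $\theta^*$ sends irreducible modules to semisimple modules.
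\end{enumerate}

Let $\T_\nu$ be the class of finite sums of $T(\la)$ with $\la\subseteq\nu$. Call
a module $Y$ \emph{$\nu$-injective} if, for every $T\in\T_\nu$ and every
\emph{semisimple} submodule $M\subseteq T$, each map $M\to Y$ extends to $T$. This
property passes to sums and summands.

An indecomposable $\nu$-injective module in $\T_\nu$ has irreducible socle.
Otherwise a nontrivial projection of the socle would extend to an endomorphism
that is neither invertible nor nilpotent.

\begin{lem}\label{bounds}
Let $b$ be a good box of $\nu$.
\begin{enumerate}
\item $\theta$ maps $\T_{\nu-b}\cap\B^-$ into $\T_\nu$, and $\theta^*$ maps
$\T_\nu\cap\B$ into $\T_{\nu-b}$.
\item If $\la\in\B$ and $b\in\la\subseteq\nu$, then $T(\la)$ is a summand of
$\theta T(\la-b)$.
\item If $Y\in\B^-$ is $(\nu-b)$-injective, then $\theta Y$ is $\nu$-injective.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Let $T(\la)$ be a summand of $\theta T(\kappa)$ with $\kappa\subseteq\nu-b$.
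By Lemma~\ref{basic}(2), $\la\cup\nu$ exceeds $\nu$ by at most one box. It lies in
$\B$, so it equals $\nu$ by parity.

Next let $T(\kappa)$ be a summand of $\theta^*T(\la)$ with $\la\subseteq\nu$. Then
$\kappa\cup(\nu-b)$ lies in $\B^-$, and it lies between $\nu-b$ and some $\nu+b'$.
By parity it equals one of these two. In the second case the constancy of
$h_i-h_{i^*}$ forces $b$ and $b'$ to have residues $i$ and $i^*$. This is
impossible since $b$ is good.

(2) This follows from (B2) and Lemma~\ref{basic}(2).

(3) Let $M\subseteq T\in\T_\nu$ be semisimple. We may assume that $T$ lies in
$\B$. A map $M\to\theta Y$ corresponds to a map $\theta^*M\to Y$. By (B4) and (1),
$\theta^*M$ is a semisimple submodule of $\theta^*T\in\T_{\nu-b}$. Extend the map
to $\theta^*T$ and use the adjunction again.
\end{proof}

\begin{lem}\label{base}
If $\nu$ has no good box, then $T(\nu)$ is irreducible or zero.
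\end{lem}

\begin{proof}
Assume $T(\nu)\ne0$. By (B3), lower tensor powers have no summand in the block of
$\nu$. Hence $\End_G(T(\nu))=D_\nu$, and every nonzero endomorphism is invertible.

Let $M\mapsto M^\tau$ be the Chevalley duality, which for $OSp(m|2n)$ is the
ordinary dual. It preserves the tensor powers of $U$ and the restriction of every
module to $G_{\bar0}$. By highest weight theory that restriction determines an
irreducible module up to parity, so $\tau$ fixes the irreducible modules. Thus
$T(\nu)^\tau$ is an indecomposable summand of $U^{\otimes|\nu|}$ in the same block,
and so it is isomorphic to $T(\nu)$.

For an irreducible $L\subseteq T(\nu)$, the composite
\[
T(\nu)\cong T(\nu)^\tau\to L^\tau\cong L\to T(\nu)
\]
is nonzero, hence invertible. So $T(\nu)=L$.
\end{proof}

\begin{prop}\label{key}
For every label $\nu$ the following hold.
\begin{enumerate}
\item[(a)] $T(\nu)$ is $\nu$-injective.
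\item[(b)] Every module in $\T_\nu$ embeds in a $\nu$-injective module in $\T_\nu$.
\item[(c)] If $T(\nu)\ne0$, it does not embed in any $U^{\otimes k}$ with
$k<|\nu|$.
\end{enumerate}
\end{prop}

\begin{proof}
We use induction on $|\nu|$. In any block, the labels contained in $\nu$, if there
are any, have a largest element $\nu'$. For modules in that block,
$\nu$-injectivity and $\nu'$-injectivity coincide. So by induction only the block
$\B$ of $\nu$ needs attention. If $\nu$ has no good box, all three statements
follow from (B3) and Lemma~\ref{base}. We therefore fix a good box $b$.

(a) By Lemma~\ref{bounds}(2), $T(\nu)$ is a summand of $\theta T(\nu-b)$. This
module is $\nu$-injective by induction and Lemma~\ref{bounds}(3).

(b) First let $T^-\in\T_{\nu-b}\cap\B^-$. By induction $T^-$ embeds in a
$(\nu-b)$-injective module $Y\in\T_{\nu-b}\cap\B^-$. Then $\theta T^-$ embeds in
$\theta Y$, which is $\nu$-injective and lies in $\T_\nu$. So (b) holds for every
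submodule of such a $\theta T^-$. This covers the $T(\la)$ with $b\in\la$.

If $b\notin\la$, then by induction $T(\la)$ embeds in a $(\nu-b)$-injective module
in $\T_{\nu-b}\cap\B$. It suffices to treat an indecomposable summand $Z$ of that
module. Its socle $L$ is irreducible, and there are two cases.

If $\theta^*L\ne0$, the unit $Z\to\theta\theta^*Z$ is nonzero on $L$, hence
injective. As $\theta^*Z\in\T_{\nu-b}$, we are done.

If $\theta^*L=0$, we claim that $Z$ is already $\nu$-injective. Let
$M\subseteq T\in\T_\nu\cap\B$ be semisimple, and let $f:M\to Z$. Write
$T=T_1\oplus T_2$, where $T_1$ collects the summands whose labels contain $b$. By
Lemma~\ref{bounds}(2) and adjunction, $L$ does not embed in $T_1$. The image of
$f$ lies in $L$, so $f$ kills $M\cap T_1$. Thus $f$ factors through the projection
of $M$ to $T_2\in\T_{\nu-b}$. It therefore extends to $T_2$, and hence to $T$.

(c) Suppose that (c) fails. By (a), $T(\nu)$ has irreducible socle, so it embeds
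in some $T(\kappa)$ with $\kappa\in\B$ and $|\kappa|\le|\nu|-2$.

The unit $T(\nu)\to\theta\theta^*T(\nu)$ is injective, because $T(\nu)$ is a
summand of $\theta T(\nu-b)$. Its target lies in $\T_\nu$, so it splits by (a).
Since $\theta^*T(\nu)\in\T_{\nu-b}$, a comparison of degrees shows that $T(\nu-b)$
is a summand of $\theta^*T(\nu)$.

Hence $T(\nu-b)$ embeds in $\theta^*T(\kappa)$, and so in some $T(\kappa')$ with
$\kappa'\subseteq\kappa+b'$. By induction and Lemma~\ref{basic}(3),
$\nu-b\subseteq\kappa+b'$. The sizes force equality, so $\kappa\subset\nu$. By (a),
the isomorphism between the socles now extends to an embedding of $T(\kappa)$ in
$T(\nu)$. Thus $T(\kappa)\cong T(\nu)$, which is absurd.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{tensor}, assuming {\rm(B1)--(B4)}]
Part (1) follows from (a). For (2), put $\nu=\la\cup\mu$. By (b), $T(\la)$ embeds
in a $\nu$-injective module $T(\rho)$ with $\rho\subseteq\nu$. The inclusion of
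the socle then extends to an embedding of $T(\mu)$ in $T(\rho)$. By (c) and
Lemma~\ref{basic}(3), $\rho$ contains both $\la$ and $\mu$. So $\rho=\nu$.
\end{proof}

\subsection{Blocks: the Cases $GL(m|n)$ and $Q(n)$}\label{glq}

Let $\delta$ be the superdimension of $V$. We encode $\la=(\alpha,\beta)$ by two
sets of vertices.
\begin{itemize}
\item For $GL(m|n)$ the vertices are the integers, and as in \cite{BS} we put
$A=\{\alpha_k-k+1\}_{k\ge1}$ and $B=\{k-\delta-\beta_k\}_{k\ge1}$.
\item For $Q(n)$ the vertices are the positive integers, $A$ is the set of parts
of $\alpha$, and $B$ is the complement of the set of parts of $\beta$.
\end{itemize}
Mark a vertex by $\wedge$, $\vee$, $\times$ or $\circ$ according as it lies in $A$
only, in $B$ only, in both, or in neither.

Put $z_a=a$ for $GL(m|n)$ and $z_a=a(a+1)$ for $Q(n)$. Adding a box to $\alpha$
moves an element of $A$ from some $a$ to $a+1$, and we give this box the residue
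$(z_a,+)$. Adding a box to $\beta$ moves an element of $B$ from some $a+1$ to $a$,
and we give it the residue $(z_a,-)$. For $Q(n)$ and $a=0$, the element simply
appears or disappears at the vertex $1$.

Set $(z,\pm)^*=(z,\mp)$. Give $(z,\pm)$ the weight $\pm\epsilon_z$ in the free
abelian group on symbols $\epsilon_z$, $z\in\C$. The weight of a label is the sum
of the weights of its boxes. The blocks are the sets of labels of a given weight;
equivalently, the function $1_A+1_B$ is fixed. Property (B2) is clear.

The good boxes correspond to the following pairs of adjacent symbols:
\begin{equation}\label{good}
{\vee}{\wedge},\ \ {\circ}{\wedge},\ \ {\vee}{\times}\quad(\text{sign }+),
\qquad
{\vee}{\wedge},\ \ {\vee}{\circ},\ \ {\times}{\wedge}\quad(\text{sign }-).
\end{equation}
For $Q(n)$, a $\wedge$ at the vertex $1$ also gives good boxes.

If there is no good box, then every $\vee$ is followed by a $\vee$ and every
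$\wedge$ is preceded by a $\wedge$. For $GL(m|n)$, all $\wedge$'s then stand to the
left of all $\vee$'s, and the other labels of the block arise by moving $\wedge$'s
to the right. For $Q(n)$ there is no $\wedge$, and the other labels arise by adding
common parts to $\alpha$ and $\beta$. This proves (B3).

For (B1) and (B4) we use the standard Casimir operators, cf.\ \cite{BS,BCK}. Let
$\sigma\in gl(V)\otimes gl(V)$ be the flip. Put $\Omega=\sigma$ for $GL(m|n)$, and
$\Omega=\sigma+c_1\sigma c_1^{-1}$ for $Q(n)$, where $c_1$ is the odd involution of
the first factor. Then $\Omega$ is an invariant element of
$\operatorname{Lie}(G)\otimes gl(V)$.

For a $G$-module $M$, let $x$ act as $\Omega$ on $M\otimes V$ and as
$-\Omega-\delta$ on $M\otimes V^*$. Let $y=x$ for $GL(m|n)$ and $y=x^2$ for $Q(n)$.
In the latter case $y$ commutes with the odd involution of the last factor. Let
$\theta_{(z,+)}M$ and $\theta_{(z,-)}M$ be the generalized $z$-eigenspaces of $y$
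on $M\otimes V$ and $M\otimes V^*$.

On $M\otimes U\otimes U$ we obtain commuting operators $x_1,x_2$ and $y_1,y_2$.
They have the following properties.
\begin{enumerate}
\item[(i)] On $M\otimes V\otimes V$ and on $M\otimes V^*\otimes V^*$, the $x_k$
satisfy the relations of the degenerate affine Hecke or Hecke--Clifford algebra.
So symmetric polynomials in $y_1,y_2$ commute with the flip \cite{K}.
\item[(ii)] On $V\otimes V^*$ and $V^*\otimes V$, the operator $\Omega$ factors
through trivial modules and acts on the invariants by $-\delta$. Hence on
$M\otimes V\otimes V^*$ and $M\otimes V^*\otimes V$, the operator $y_1-y_2$ kills
the image of every insertion of an invariant, and it is killed by every
contraction.
\item[(iii)] The flip $M\otimes V\otimes V^*\to M\otimes V^*\otimes V$ intertwines
$(x_1,x_2)$ with $(x_2,x_1)$ up to error terms. These are sums of contractions
followed by insertions, since they are given by $\Omega$ on the last two factors.
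\end{enumerate}

Decompose $U^{\otimes k}$ into the summands $\theta_{i_k}\cdots\theta_{i_1}\C$, and
give each summand the sum of the weights of $i_1,\dots,i_k$. Insertions and
contractions preserve weight by (ii). Flips of like factors preserve weight by (i).

For a flip of unlike factors, let $K$ be the generalized kernel of $y_1-y_2$. By
(ii), the error terms in (iii) vanish on the other generalized eigenspaces of
$y_1-y_2$ and have image in $K$. So on those other eigenspaces the flip
interchanges the two eigenvalues, and it maps $K$ to $K$. Hence it preserves weight
too. By the first fundamental theorem, all $G$-maps between tensor powers preserve
weight.

Modulo maps factoring through lower powers, the operators $y$ on
$V^{\otimes|\alpha|}\otimes (V^*)^{\otimes|\beta|}$ are given by the Jucys--Murphy
elements of the symmetric groups or Sergeev algebras. On the irreducible module
labeled by $\la$, their eigenvalues are the numbers $z_a$ attached to the boxes of
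$\la$ \cite{K}. So $T(\la)$ has the weight of $\la$, and (B1) follows. Moreover,
$\theta_i$ shifts the weight by the weight of $i$. This holds for all modules,
since every module embeds in an injective one.

It remains to prove (B4). The argument is the familiar one from categorical
$sl_2$-actions \cite{CR}. Let $b$ be a good box of $\nu$ of residue $i$, so that
$\theta=\theta_i$ and $\theta^*=\theta_{i^*}$. Each pattern in \eqref{good}, and
the extra pattern for $Q(n)$, contains a vertex at which $1_A+1_B=1$. Subtracting
the weight of $i$ twice changes this value by $2$, and no label has the resulting
weight. So $\theta_{i^*}N=0$ for all $N\in\B^-$.

Let $L\in\B$ be irreducible with $\theta^*L\ne0$, and choose an irreducible
$N\subseteq\theta^*L$. By adjunction $\theta N$ maps onto $L$, so $\theta^*L$ is a
quotient of $\theta_{i^*}\theta_iN$. Let $C$ be the sum of all submodules of
$N\otimes U\otimes U$ isomorphic to $N$. It is stable under all endomorphisms, and
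it contains the images of the error terms in (iii).

Modulo $C$, the flip therefore identifies $\theta_{i^*}\theta_iN$ with
$\theta_i\theta_{i^*}N=0$. So $\theta_{i^*}\theta_iN\subseteq C$. This module is
semisimple, and hence so is $\theta^*L$.

\subsection{Blocks: the Case $OSp(m|2n)$}\label{osp}

Here we use the results of Comes and Heidersdorf \cite{CH} on Deligne's category
with parameter $\delta=m-2n$, which we now recall. Let $\la'$ be the transpose of
$\la$, and put
\[
X_\la=\{\la'_k-k+1-\delta/2\}_{k\ge1}.
\]
Mark each positive $j\in\delta/2+\Z$ by $\wedge$, $\vee$, $\times$ or $\circ$
according as $X_\la$ contains $j$ only, $-j$ only, both, or neither. For even
$\delta$, mark $0$ by $\diamond$ if $0\in X_\la$ and by $\circ$ otherwise.

Caps are drawn in two stages. First, repeatedly join a $\vee$ or $\diamond$ to a
$\wedge$ on its right with only $\times$, $\circ$ and already joined vertices in
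between. Then join the remaining $\wedge$'s in consecutive pairs from the left.
Reversing a cap interchanges $\vee$ and $\wedge$ at its two ends and leaves
$\diamond$ unchanged.

The indecomposable objects $R(\la)$ of Deligne's category are indexed by
partitions. A full tensor functor sends $R(\la)$ to $T(\la)$. The split
Grothendieck ring has a basis $[\la]$ with the following properties \cite{CH}.
\begin{itemize}
\item $R(\la)$ is the sum of the $[\mu]$ obtained from $\la$ by reversing a subset
of its caps.
\item Multiplication by the generating object sends $[\la]$ to the sum of all
$[\la\pm b]$.
\item $\dim\Hom(R(\la),R(\mu))$ is the number of terms common to $R(\la)$ and
$R(\mu)$.
\end{itemize}

A box has residue $i$ if adding it moves an element of $X_\la$ from $i-\frac12$ to
$i+\frac12$. Put $i^*=-i$. Two labels lie in the same block if their symbols
$\times$, $\circ$, $\diamond$ stand at the same vertices and, when there is no
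$\diamond$, their numbers of $\wedge$'s have the same parity. Reversing caps
preserves blocks, so (B1) holds.

The first condition says that all $h_i-h_{-i}$ agree. Given the first, the second
says that $h_0$ (for odd $\delta$) or $h_{1/2}$ (for even $\delta$) has the same
parity for both labels. This gives (B2). For its last assertion, note that $\la$
and $\nu$ have the same $h_i$ and the same $h_{-i}$, where $i$ is the residue of
$b$.

For $|i|\ge1$ the good boxes are again given by \eqref{good}, at two adjacent
positive vertices, with the sign of $i$. The other good boxes come from a $\wedge$
at the vertex $\frac12$, and from ${\circ}{\wedge}$ or ${\diamond}{\wedge}$ at the
vertices $0,1$. If there is no good box, there is no $\wedge$ at all. The other
labels of the block then arise by changing $\vee$'s into $\wedge$'s, which moves
elements of $X_\la$ to the right. This proves (B3).

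For (B4), we list the action of $\theta$ on the elements $[\kappa]$ with
$\kappa\in\B^-$, according to the pattern of the good box of $\nu$.
\begin{enumerate}
\item For ${\circ}{\wedge}$, ${\times}{\wedge}$, ${\vee}{\circ}$ or
${\vee}{\times}$ at positive vertices, it interchanges a $\circ$ or $\times$ with
the adjacent $\vee$ or $\wedge$.
\item For ${\vee}{\wedge}$, it replaces ${\times}{\circ}$ or ${\circ}{\times}$ by
${\vee}{\wedge}+{\wedge}{\vee}$.
\item For ${\diamond}{\wedge}$, it replaces ${\circ}{\times}$ by
${\diamond}{\wedge}+{\diamond}{\vee}$.
\item For a $\wedge$ at $\frac12$, it interchanges $\vee$ and $\wedge$ at that
vertex.
\item For ${\circ}{\wedge}$ at $0,1$, it replaces ${\diamond}{\circ}$ by whichever
of ${\circ}{\wedge}$ and ${\circ}{\vee}$ has the parity of $\B$.
\end{enumerate}

In case (1) the caps are carried along. In cases (2) and (3) one small cap is
added, and its two orientations are summed.

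For (4) and (5), observe that the pairs of vertices joined by caps do not depend on
whether the leftmost symbol other than $\times,\circ$ is $\vee$, $\wedge$ or
$\diamond$. Indeed, after the first stage is applied to the other symbols, the
unjoined ones read $\wedge\cdots\wedge\vee\vee\cdots$. In each of the three cases
the leftmost symbol is joined to the first of these $\wedge$'s, if there is one,
and the remaining $\wedge$'s are joined in pairs. The operations (4) and (5) also
commute with reversing caps. In (5), reversing the cap at $\diamond$ changes the
parity of the number of $\wedge$'s, and so changes the symbol chosen at the vertex
$1$, as required.

In every case, therefore, $\theta R(\kappa)=R(\kappa^+)$ for an injective map
$\kappa\mapsto\kappa^+$. Apply this to the injective hulls $I(N)$ of the
irreducible modules $N\in\B^-$. The modules $\theta I(N)$ are injective, and the
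nonzero ones are indecomposable and pairwise non-isomorphic. For an irreducible
$L\in\B$, the length of $\theta^*L$ is
\[
\sum_N\dim\Hom_G(\theta^*L,I(N))=\sum_N\dim\Hom_G(L,\theta I(N))\le1 .
\]
This proves (B4), and so Theorem~\ref{tensor} holds for the first three families.

\section{Tensor Modules for $P(n)$}\label{peri}

The supergroup $P(n)$ has no duality fixing the irreducible modules, and the left
and right adjoints of its translation functors differ. We therefore use a different
induction. It relies on the decomposition $-\otimes V=\bigoplus_{j\in\Z}\theta_j$
into exact functors from \cite{BDE}, and on three known facts. The \emph{residue}
of a box is its content or the negative of its content. This sign and the numbering
of the $\theta_j$ are chosen so that the facts read as follows.
\begin{enumerate}
\item[(P1)] $\theta_{j-1}$ is left adjoint to $\theta_j$, and
$\theta_j\theta_{j\pm1}\theta_j\cong\theta_j$. Each $\theta_j$ sends an
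indecomposable injective module to an indecomposable injective module or to zero
\cite{BDE}.
\item[(P2)] If $b$ is an addable box of $\la$ of residue $j$, then
$\theta_jT(\la)\cong T(\la+b)$ \cite{CE}.
\item[(P3)] $T(\la)=0$ if $\la\supseteq(n+1,n,\dots,1)$ \cite{CE}.
\end{enumerate}

By (P1), $\theta_j$ sends a module with irreducible socle to a module with
irreducible socle or to zero. By (P2), every nonzero $T(\la)$ thus has irreducible
socle. Irreducible $P(n)$-modules have only scalar endomorphisms, so
Theorem~\ref{tensor}(1) holds.

\begin{lem}\label{pinc}
If $T(\la)\ne0$ embeds in $T(\kappa)$, then $\la\subseteq\kappa$.
\end{lem}

\begin{proof}
By (P3) there is $a\in\{0,\dots,n\}$ with $\la_{a+1}\le n-a$. Let $V'\subset V$ be
spanned by the even vectors of weights $\epsilon_1,\dots,\epsilon_a$ and the odd
vectors of weights $-\epsilon_{a+1},\dots,-\epsilon_n$. Then
$e_\la (V')^{\otimes|\la|}\ne0$ by the hook condition in \eqref{cw}.

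So $\Sch_\la$ has a weight whose coordinates have absolute values adding up to
$|\la|$. Such a weight occurs in no lower tensor power. It therefore occurs in
$T(\la)$, and Lemma~\ref{basic}(3) applies.
\end{proof}

Encode $\la$ by the lattice path $g_\la(j)=|j|+2h_j(\la)$, $j\in\Z$, where $h_j$
counts the boxes of residue $j$. The steps of the path are $\pm1$. Its peaks are
the removable boxes and its valleys are the addable boxes. Also
$g_{\la\cup\mu}=\max(g_\la,g_\mu)$.

If $\kappa$ has a peak at $j$, define $\kappa^\flat$ by sliding the two steps of
the peak to the left past the preceding step. Thus
\begin{equation}\label{slide}
g_{\kappa^\flat}(j-1)=g_\kappa(j-2)+1,\qquad g_{\kappa^\flat}(j)=g_\kappa(j-2),
\end{equation}
and the other values are unchanged.

\begin{lem}\label{slidelem}
We have $\theta_{j-1}T(\kappa)\cong T(\kappa^\flat)$ and
$\theta_jT(\kappa^\flat)\cong T(\kappa)$.
\end{lem}

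\begin{proof}
By (P2), $T(\kappa)$ is in the image of $\theta_j$ and $T(\kappa^\flat)$ is in the
image of $\theta_{j-1}$. So by the relations in (P1) the two isomorphisms are
equivalent. If the preceding step goes down, then $\kappa^\flat$ is $\kappa$ plus a
box of residue $j-1$. If it goes up, then $\kappa$ is $\kappa^\flat$ plus a box of
residue $j$. In either case (P2) gives one of the two isomorphisms.
\end{proof}

\begin{lem}\label{raise}
Let $L=\soc T(\la)$, and suppose that $\theta_{j-1}L\ne0$. Then one of the
following holds.
\begin{enumerate}
\item $\la$ has a peak at $j$.
\item The steps of $g_\la$ from $j-2$ to $j+1$ are down, up, up. Moreover $T(\la)$
embeds in $T(\la^+)$, where $\la^+$ is obtained by adding boxes of residues $j-1$
and $j$.
\end{enumerate}
\end{lem}

\begin{proof}
The unit $T(\la)\to\theta_j\theta_{j-1}T(\la)$ is nonzero on $L$, hence injective.
If $\la$ has a valley at $j-1$, then (1) or (2) holds, according as the step from
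$j$ to $j+1$ goes down or up.

Suppose that there is no valley at $j-1$. The module $\theta_{j-1}T(\la)$ is
indecomposable, say $T(\kappa)$. By (P2) and Lemma~\ref{basic}(2), $\kappa$ is
properly contained in some $\la+b$. The action of $-1\in G_{\bar0}$ gives
$|\kappa|\equiv|\la|+1\pmod 2$, so $|\kappa|<|\la|$.

Now $T(\la)$ embeds in $\theta_jT(\kappa)=T(\mu)$. By Lemmas~\ref{pinc}
and~\ref{basic}(2) we have $\la\subseteq\mu\subseteq\kappa+b'$ for some box $b'$.
Hence $\la=\mu=\kappa+b'$. As $T(\kappa+b')$ occurs only once in
$T(\kappa)\otimes V$, (P2) shows that $b'$ has residue $j$. So (1) holds.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{tensor}{\rm(2)} for $P(n)$]
Let $T(\la)$ and $T(\mu)$ have the same socle $L$. Put $D(j)=|g_\la(j)-g_\mu(j)|$.
We use induction on the distance $d=\sum_jD(j)$, the case $d=0$ being trivial.

By symmetry we may assume that $\mu$ has a removable box outside $\la$, say of
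residue $j$. Then $g_\mu(j)>g_\la(j)$. By (P2) and adjunction,
$\theta_{j-1}L\ne0$. So Lemma~\ref{raise} applies to $\la$.

In case (2) of that lemma, both paths rise from $j-1$ to $j$. So $g_\mu$ exceeds
$g_\la$ at both points, and $\la^+\cup\mu=\la\cup\mu$. The pair $(\la^+,\mu)$ has
smaller distance, and $T(\la^+)$ has socle $L$. We conclude by induction.

In case (1), the labels $\la$, $\mu$ and $\la\cup\mu$ all have a peak at $j$. By
Lemma~\ref{slidelem}, $T(\la^\flat)$ and $T(\mu^\flat)$ both contain
$\theta_{j-1}L\ne0$, so they have the same socle. By \eqref{slide},
$\la^\flat\cup\mu^\flat=(\la\cup\mu)^\flat$. Applying the exact functor $\theta_j$,
we see that the assertion for $(\la^\flat,\mu^\flat)$ implies the assertion for
$(\la,\mu)$.

The slide replaces the two equal values $D(j-1)$ and $D(j)$ by $D(j-2)$. So the
quantity $d-2D(\text{peak})$ is unchanged. Slide the common peak repeatedly, until
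it lies so far to the left that the two paths agree there. The distance has then
dropped by $2D(j)>0$, and induction finishes the proof.
\end{proof}

This completes the proof of Theorem~\ref{tensor}, and with it the proofs of
Theorem~\ref{main} and Corollary~\ref{quot}.

\end{document}
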